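\documentclass[pdflatex,sn-mathphys-num]{sn-jnl}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{thmstyleone}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[The weak topology and linear isomorphism]%
{The weak topology and linear isomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\abstract{Avil\'es and Kalenda
[\emph{RACSAM} \textbf{104} (2010), 337--352, Problem~10]
asked whether being a subspace of a weakly compactly generated space
depends only on the weak topology. We prove that every isomorphic
property does: two real Banach spaces are homeomorphic in their weak
topologies if and only if they are linearly isomorphic. It is enough
that they have homeomorphic nonempty weakly open subsets. The proof
rests on a description of all weakly continuous maps between Banach
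spaces. Near each point, such a map is a bounded perturbation of a
combination of finitely many linear operators with bounded variable
coefficients. In particular, \(\ell_p\)-generation and smoothness of
power type \(p\) are invariants of the weak topology, and \(\ell_p\)
and \(\ell_q\) are not weakly homeomorphic for \(p\ne q\).}

\keywords{Weak topology, Homeomorphism, Banach space generation,
Fredholm operator}

\pacs[MSC Classification]{46B80, 46B26, 46B03, 57N17}

\maketitle

\section{Introduction}\label{sec:introduction}

All Banach spaces in this paper are real, and operators are bounded
and linear. A map between subsets of Banach spaces is \emph{weakly
continuous} if it is continuous for the two weak topologies; \emph{weak
homeomorphisms} are defined accordingly. We say that \(Z\)
\emph{generates} \(X\) if some operator from \(Z\) to \(X\) has dense
range. The weakly compactly generated (WCG) spaces are those generated
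by reflexive spaces.

Fabian, Godefroy, H\'ajek and Zizler \cite{FGHZ} studied a scale of
classes that runs from the Hilbert generated spaces to their subspaces.
Fang, Zhang, Xu and Liu \cite[Theorem~1]{FZXL} recently showed that,
for \(1<p\le2\) and at every density, a space with modulus of
smoothness of power type \(p\) is generated by some \(\ell_p(\Gamma)\).
These classes are defined through linear operators. The WCG class also
has a topological description: \(X\) is WCG exactly when its weak
topology has a dense \(\sigma\)-compact subset. Reflexive spaces and
weakly Lindel\"of determined spaces have descriptions of the same kind
\cite[Theorem~11]{AK}. Avil\'es and Kalenda \cite[Problem~10]{AK} asked
whether a space weakly homeomorphic to a subspace of a WCG space is
again a subspace of a WCG space. The same can be asked of
\(\ell_p\)-generation, and ultimately of any isomorphic property.

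Closely related structures retain little linear information. The norm
topology of an infinite-dimensional space determines only its density
\cite{Torunczyk}, and a Lipschitz equivalence need not preserve the WCG
property \cite{AL}. Banakh \cite{Banakh-balls,Banakh-weak} studied the
classification of weak unit balls, and of weak topologies up to
sequential homeomorphism. All infinite-dimensional separable reflexive
spaces fall into a single class in both senses. We know of no earlier
result that distinguishes the weak topologies of two such spaces.

\begin{theorem}\label{thm:main}
For Banach spaces \(X\) and \(Y\), the following statements are
equivalent.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item \(X\) and \(Y\) are linearly isomorphic.
\item \(X\) and \(Y\) are weakly homeomorphic.
\item Some nonempty weakly open subset of \(X\) is weakly homeomorphic
      to a weakly open subset of \(Y\).
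\end{enumerate}
\end{theorem}

No separability, reflexivity or uniform continuity is assumed. The
linear operators come from the following theorem, which applies to
every weakly continuous map.

\begin{theorem}\label{thm:structure}
Let \(\Omega\subset X\) be weakly open, let \(h:\Omega\to Y\) be weakly
continuous, and let \(x_0\in\Omega\). There are a weakly open set
\(U\) with \(x_0\in U\subset\Omega\), operators
\(S_1,\dots,S_r:X\to Y\), \(r\ge0\), and a constant \(K\) such that for
every \(z\in U\) we can write
\begin{equation}\label{eq:structure}
  h(z)=\sum_{i=1}^r\lambda_i(z)S_iz+b(z),\qquad
  \sum_{i=1}^r|\lambda_i(z)|\le K,\quad \|b(z)\|\le K .
\end{equation}
Moreover, for every finite-dimensional \(H\subset X^*\) there is
\(g\in Y^*\) such that \(S_1^*g,\dots,S_r^*g\) are linearly independent
modulo \(H\).
\end{theorem}

The proof exploits the unboundedness of weak neighbourhoods. Each
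function \(g\circ h\), \(g\in Y^*\), is bounded on a slab defined by
finitely many functionals. We minimize their number by a Baire category
argument in \(Y^*\). On an open dense set of \(g\), their span then
becomes unique modulo a fixed finite-dimensional space, and it has a
basis that depends linearly on \(g\). For a homeomorphism,
\eqref{eq:structure} yields a Fredholm operator from \(X\) to \(Y\),
and a homotopy argument shows that its index is zero.

The idea of attaching finite supports to a nonlinear map comes from the
theory of the spaces \(C_p(K)\), in particular from Gul'ko
\cite{Gulko} and Okunev \cite{Okunev}. The passage from subspaces to
linear maps in Section~\ref{sec:structure} is modelled on the classical
coordinatization argument of projective geometry. The use of
finite-dimensional quotients in Lemma~\ref{lem:index} is in the spirit
of Gorelik's principle \cite{Gorelik}.

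\section{Controlling functionals}\label{sec:control}

For a finite-dimensional subspace \(G\subset X^*\), put
\[
  G_\perp=\bigcap_{f\in G}\ker f,\qquad
  \|z\|_G=\sup\{|f(z)|:f\in G,\ \|f\|\le1\}.
\]
Every linear functional on \(G\) is the evaluation at a point of \(X\),
and every nonempty weakly open set contains a translate of some
\(G_\perp\). We identify \(X^*/G\) with \((G_\perp)^*\). The dimension
of the span of \(n\) functionals modulo \(G\) is the rank of their
restrictions to \(G_\perp\). It is therefore a weak\(^*\) lower
semicontinuous function of the \(n\)-tuple. In category arguments,
\(Y^*\) carries its norm topology.

In this section and the next, \(h\) is as in
Theorem~\ref{thm:structure}. A translation changes only the bounded
term in \eqref{eq:structure}, so we assume \(x_0=0\). We also shrink
\(\Omega\) to the form \(\{z:|f_j(z)|<1,\ j\le m\}\), with the \(f_j\)
linearly independent.

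We use the following factorization theorem
\cite[Section~0.2]{Arhangelskii}: a continuous real function on a dense
subspace of a product of separable metrizable spaces factors
continuously through the projection onto countably many coordinates.
A Hamel basis of \(X^*\) containing the \(f_j\) embeds \(\Omega\), with
its weak topology, densely in a product of intervals and lines. Thus
for every \(g\in Y^*\) there is a subspace \(D\subset X^*\) of at most
countable dimension such that \(g\circ h\) is
\(\sigma(X,D)\)-continuous. We say that such a \(D\) \emph{determines}
\(g\). Any larger subspace of countable dimension does so too.

Let \(U\subset\Omega\) be a weak neighbourhood of \(0\), and let
\(N\ge1\) be an integer. A tuple \(u=(u_1,\dots,u_s)\) in \(X^*\)
\emph{\((U,N)\)-controls} \(g\in Y^*\) if \(\|u_i\|\le N\) for all
\(i\) and
\[
  z\in U,\quad |u_i(z)|<1/N\ \ (i\le s)
  \quad\Longrightarrow\quad |g(h(z))|\le N .
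\]
This relation persists when \(N\) is increased or \(U\) is decreased.
Since the inequalities on the left are strict, it is closed under
weak\(^*\) limits in \(g\) and \(u\) together. By weak\(^*\)
compactness, the set \(A(U,s,N)\) of all \(g\) that are
\((U,N)\)-controlled by an \(s\)-tuple is closed.

Continuity of \(g\circ h\) at \(0\) shows that the sets
\(A(\Omega,s,N)\) cover \(Y^*\). By Baire's theorem, there is a
\emph{least} integer \(r\ge0\) such that \(A(U,r,N)\) has nonempty
interior for some \(U\) and \(N\). If \(r=0\), this set is convex and
symmetric, so it contains a ball about \(0\). Then \(h\) is bounded on
\(U\), and Theorem~\ref{thm:structure} holds. From now on we assume
\(r\ge1\).

\begin{lemma}\label{lem:generic}
Fix \(U\), \(N\) and a subspace \(D\subset X^*\). Consider the set of
all \(g\) that are \((U,N)\)-controlled by some \(r\)-tuple which is
linearly dependent modulo \(D\). This set is nowhere dense if \(D\) is
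finite-dimensional, and meagre if \(D\) has countable dimension.
\end{lemma}

\begin{proof}
The second assertion follows from the first, so let \(\dim D<\infty\).
Suppose that \(u\) controls \(g\) and that \(f=\sum_ic_iu_i\in D\),
where \(\max_i|c_i|=|c_j|=1\). Then \(\|f\|\le rN\), so
\(|f|<1/(2N)\) on
\[
  U'=\{z\in U:\|z\|_D<1/(2rN^2)\}.
\]
If \(z\in U'\) and \(|u_i(z)|<1/(2rN)\) for all \(i\ne j\), then
\(|u_j(z)|<1/N\). Hence \(g\in A(U',r-1,2rN)\). This closed set has
empty interior by the choice of \(r\).
\end{proof}

We now fix \(U\) such that \(A(U,r,N)\) has nonempty interior for some
\(N\). After shrinking it, we have \(U+(G_0)_\perp=U\) for a
finite-dimensional \(G_0\subset X^*\). We write \emph{\(N\)-controls}
for \((U,N)\)-controls, and we put \(N^+=2rN^2\).

\begin{lemma}\label{lem:elimination}
Suppose that the \(r\)-tuples \(u'\) and \(u''\) \(N\)-control \(g'\)
and \(g+g'\), respectively. Let \(L\) be the span of their entries.
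\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item If \(G\supset G_0\) is finite-dimensional, \(x\in U\) and
      \(\|x\|_{G\cap L}<N^{-2}\), then \(|g(h(z))|\le2N\) for some
      \(z\in x+G_\perp\).
\item If \(D\supset G_0\) determines \(g\) and \(u'\) is linearly
      independent modulo \(D\), then \(D\cap L\) is spanned by an
      \(r\)-tuple that \(N^+\)-controls \(g\).
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Extend the evaluation at \(x\) from \(G\cap L\) to a functional
\(\ell\) on \(L\) with \(\|\ell\|<N^{-2}\). The functional \(\ell\) and
the evaluation at \(x\) on \(G\) have a common linear extension to
\(G+L\), which is the evaluation at some \(z\in X\). Then
\(z\in x+G_\perp\subset U\), and all entries of \(u'\) and \(u''\) have
modulus less than \(1/N\) at \(z\). So \(g'(h(z))\) and
\((g+g')(h(z))\) both have modulus at most \(N\).

(ii) The space \(F=D\cap L\) meets the \(r\)-dimensional span of \(u'\)
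trivially, so \(\dim F\le r\). Let \(v\) be an Auerbach basis of \(F\),
completed by zeros to an \(r\)-tuple. If \(x\in U\) and
\(|v_i(x)|<1/N^+\) for all \(i\), then \(\|x\|_F<N^{-2}\). Apply (i) to
every finite-dimensional \(G\) with \(G_0+F\subset G\subset D\). The
resulting points \(z\) converge to \(x\) in \(\sigma(X,D)\) as \(G\)
increases. Therefore \(|g(h(x))|\le2N\le N^+\).
\end{proof}

A function may be bounded on several unrelated slabs. The next lemma
shows that, after the minimization above, this does not happen for a
typical \(g\circ h\).

\begin{lemma}\label{lem:canonical}
There are an integer \(N\), a finite-dimensional \(G\supset G_0\), and
an open dense subset \(O\) of \(\{g\in Y^*:\|g\|<3\}\) with the
following properties.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item Every \(g\) with \(\|g\|<4\) is \(N\)-controlled by an
      \(r\)-tuple.
\item For \(g\in O\), all \(r\)-tuples that \(N^+\)-control \(g\) span
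      the same subspace \(E(g)\) of \(X^*/G\), and \(\dim E(g)=r\).
\item If a net \((g_\alpha)\) in \(O\) converges weak\(^*\) to
      \(g\in O\), then along a subnet there are bases of
      \(E(g_\alpha)\) converging weak\(^*\) to a basis of \(E(g)\).
\item For each \(g\in O\), the inclusion \(E(g)\subset E(g')+E(g+g')\)
      holds for all \(g'\in O\cap(O-g)\) outside a meagre set.
\item If \(g,g',g+g'\in O\), then
      \(\dim\bigl(E(g)+E(g')+E(g+g')\bigr)\le2r\).
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let \(A(U,r,N_0)\) contain a ball with centre \(g_*\) and radius
\(2\eta\). Given \(\|g\|<\eta\), choose \(D\supset G_0\) determining
\(g\). By Lemma~\ref{lem:generic}, there is \(g'\) with
\(\|g'-g_*\|<\eta\) whose \(N_0\)-controlling \(r\)-tuples are all
independent modulo \(D\). Both \(g'\) and \(g+g'\) lie in
\(A(U,r,N_0)\), so Lemma~\ref{lem:elimination}(ii) gives
\(g\in A(U,r,N_0^+)\). It follows that \(tg\in A(U,r,tN_0^+)\) for
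every integer \(t\ge1\). Take \(N=tN_0^+\) with \(t\eta\ge4\).

(ii) Put \(N_1=N^+\) and \(N_2=N_1^+\). By the choice of \(r\), there
is \(g_0\notin A(U,r-1,N_2)\) with \(\|g_0\|<1\). For every
\((r-1)\)-tuple \(v\) in the unit ball of \(X^*\), some \(x\in U\)
therefore satisfies
\[
  |v_i(x)|<1/N_2\quad(i<r),\qquad |g_0(h(x))|>N_2\ge2N_1 .
\]
By weak\(^*\) compactness, finitely many such points \(x_1,\dots,x_n\)
serve for all \(v\). Use the weak continuity of \(g_0\circ h\) to
choose a finite-dimensional \(G\supset G_0\) such that
\(|g_0\circ h|>2N_1\) on each set \(x_l+G_\perp\).

Let \(u'\) and \(u''\) be \(r\)-tuples that \(N_1\)-control \(g\) and
\(g_0+g\), and let \(L\) be the span of their entries. We claim that
\(\dim(G\cap L)\ge r\). Otherwise, take for \(v\) an Auerbach basis of
\(G\cap L\), completed by zeros. We obtain an index \(l\) with
\(\|x_l\|_{G\cap L}<r/N_2<N_1^{-2}\). By
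Lemma~\ref{lem:elimination}(i), \(|g_0\circ h|\le2N_1\) at some point
of \(x_l+G_\perp\), a contradiction. Thus \(L\) has dimension at most
\(r\) modulo \(G\).

Lemma~\ref{lem:generic} gives an open dense subset \(O\) of
\(\{\|g\|<3\}\) such that, for \(g\in O\), all \(r\)-tuples that
\(N_1\)-control \(g\) or \(g_0+g\) are independent modulo \(G\). For
\(g\in O\), fix \(u''\), which exists by (i). The preceding paragraph
shows that every \(u'\) has the same span modulo \(G\) as \(u''\).

(iii) Choose \(r\)-tuples that \(N\)-control \(g_\alpha\), and pass to
a weak\(^*\) convergent subnet. The limit \(N\)-controls \(g\), so (ii)
applies.

(iv) Choose \(D\supset G\) determining \(g\). Outside a meagre set of
\(g'\), every \(r\)-tuple that \(N\)-controls \(g'\) is independent
modulo \(D\). For such \(g'\), Lemma~\ref{lem:elimination}(ii) gives an
\(r\)-tuple that \(N^+\)-controls \(g\) and whose entries lie, modulo
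\(G\), in \(E(g')+E(g+g')\). By (ii), this tuple spans \(E(g)\).

(v) For fixed \(g\), the bound holds for a dense set of
\(g'\in O\cap(O-g)\) by (iv). It extends to all such \(g'\) by (iii)
and the lower semicontinuity of the rank.
\end{proof}

\section{Local structure of weakly continuous maps}\label{sec:structure}

We keep \(N\), \(G\), \(O\) and \(E\) from Lemma~\ref{lem:canonical}.
Part (v) will be used in the following form: if two of the spaces
\(E(g)\), \(E(g')\), \(E(g+g')\) intersect trivially, then their sum
contains the third.

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
\emph{Step 1: a choice of bases.}
Fix \(g_1\in O\) with \(\|g_1\|<1\), and a basis \(e_1,\dots,e_r\) of
\(E(g_1)\). Let \(O'\) consist of those \(g\) with \(\|g\|<2\) and
\(g,g_1+g\in O\) for which any two of
\[
  E(g_1),\qquad E(g),\qquad E(g_1+g)
\]
intersect trivially. By Lemma~\ref{lem:canonical}(iii) and the lower
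semicontinuity of the rank, \(O'\) is open.

It is also dense in \(\{\|g\|<2\}\). Outside a meagre set of \(g\),
Lemma~\ref{lem:generic} shows that \(E(g)\) and \(E(g_1+g)\) both meet
\(E(g_1)\) trivially, and Lemma~\ref{lem:canonical}(iv) gives
\(E(g_1)\subset E(g)+E(g_1+g)\). The last sum then has dimension
\(2r\), so it is direct.

For \(g\in O'\) we have \(e_i\in E(g)\oplus E(g_1+g)\). Hence there is
a unique \(\tau_i(g)\) such that
\begin{equation}\label{eq:tau}
  \tau_i(g)\in E(g),\qquad e_i+\tau_i(g)\in E(g_1+g).
\end{equation}
Since \(E(g_1)\cap E(g_1+g)=\{0\}\), the vectors
\(\tau_1(g),\dots,\tau_r(g)\) form a basis of \(E(g)\).

The maps \(\tau_i:O'\to X^*/G\) are continuous for the weak\(^*\)
topologies. Indeed, let \(g_\alpha\to g\) weak\(^*\) in \(O'\). Every
subnet has a further subnet along which bases of \(E(g_\alpha)\) and
\(E(g_1+g_\alpha)\) converge to bases of \(E(g)\) and \(E(g_1+g)\).
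The \(2r\) limit vectors are independent, so there are \(2r\) points of
\(G_\perp\) biorthogonal to them. Evaluation at these points shows that
the coordinates of \(e_i\) in the approximating bases converge to its
coordinates in the limit basis. Thus \(\tau_i(g_\alpha)\to\tau_i(g)\).

\smallskip
\emph{Step 2: additivity.}
Choose an open ball \(B_0\) with \(B_0\subset O'\) and
\(2B_0\subset O'\). We show that
\begin{equation}\label{eq:additive}
  \tau_i(g+g')=\tau_i(g)+\tau_i(g')\qquad(g,g'\in B_0).
\end{equation}
Fix \(g\). By continuity and Lemma~\ref{lem:generic}, it suffices to
treat those \(g'\) for which the sum \(E(g_1)+E(g)+E(g')\) is direct.
Then \(E(g+g')\subset E(g)\oplus E(g')\), and we write
\(\tau_i(g+g')=a+a'\) with \(a\in E(g)\), \(a'\in E(g')\).

The space \(E(g_1+g)\) lies in \(E(g_1)\oplus E(g)\), so it meets
\(E(g')\) trivially. Consequently
\[
  e_i+a+a'\in E(g_1+g+g')\subset E(g_1+g)\oplus E(g').
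\]
Comparing components gives \(e_i+a\in E(g_1+g)\), and hence
\(a=\tau_i(g)\) by the uniqueness in \eqref{eq:tau}. Interchanging
\(g\) and \(g'\) gives \(a'=\tau_i(g')\). This proves
\eqref{eq:additive}.

\smallskip
\emph{Step 3: the operators.}
Applying \eqref{eq:additive} to \(g,g'\) and to two copies of their
midpoint, we get
\[
  \tau_i(g)+\tau_i(g')=2\tau_i\bigl(\tfrac12(g+g')\bigr)
  \qquad(g,g'\in B_0).
\]
Being continuous, \(\tau_i\) is affine on \(B_0\). If \(g_2\) is the
centre of \(B_0\), there is thus a linear map
\(T_i:Y^*\to(G_\perp)^*\) with
\(\tau_i(g_2+g)=\tau_i(g_2)+T_ig\) for small \(g\).

For \(z\in G_\perp\), the functional \(g\mapsto(T_ig)(z)\) is
weak\(^*\) continuous on a ball. By the Krein--\v Smulian theorem it is
given by a vector \(S_iz\in Y\). The map \(S_i:G_\perp\to Y\) is linear
and weakly continuous, hence bounded. We extend it to an operator on
\(X\), using that \(G_\perp\) has finite codimension. Choose
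\(v_i\in X^*\) representing \(\tau_i(g_2)\). For all small \(g\), the
functionals
\[
  v_1+S_1^*g,\ \dots,\ v_r+S_r^*g
\]
represent a basis of \(E(g_2+g)\).

\smallskip
\emph{Step 4: the estimate.}
Choose \(z_1,\dots,z_r\in G_\perp\) with \(v_i(z_l)=\delta_{il}\). Take
\(\eta>0\) so small that, for \(\|g\|\le\eta\), we have
\(g_2+g\in B_0\) and the matrix \(\bigl((v_i+S_i^*g)(z_l)\bigr)\) has
an inverse of norm at most \(2\). For such \(g\), let the \(r\)-tuple
\(u\) \(N\)-control \(g_2+g\). Then
\[
  u_j=\sum_{i=1}^rc_{ji}(v_i+S_i^*g)+w_j,\qquad w_j\in G .
\]
Evaluation at the points \(z_l\) bounds the \(c_{ji}\) independently of
\(g\), and the norms \(\|w_j\|\) are then bounded as well. So there is
\(\delta>0\) with the following property. If \(z\) belongs to
\[
  U_1=\{z\in U:\|z\|_G<\delta,\ |v_i(z)|<\delta\ (i\le r)\},
\]
and if \(\|g\|\le\eta\) and \(\max_i|g(S_iz)|\le\delta\), then
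\(|u_j(z)|<1/N\) for all \(j\), whence \(|(g_2+g)(h(z))|\le N\). The
same holds with \(g=0\). Subtracting and using homogeneity, we find a
constant \(K\) such that
\[
  |g(h(z))|\le K\|g\|+K\max_i|g(S_iz)|\qquad(z\in U_1,\ g\in Y^*).
\]
The right side is the support function of the sum of the ball of radius
\(K\) in \(Y\) and the absolutely convex hull of
\(KS_1z,\dots,KS_rz\). This sum is closed and convex, so it contains
\(h(z)\). That is \eqref{eq:structure}, on the weak interior of
\(U_1\).

Finally, let \(H\subset X^*\) be finite-dimensional. By
Lemma~\ref{lem:generic}, there is a small \(g\) such that the
\(r\)-tuples that \(N\)-control \(g_2+g\) are independent modulo
\(H+G+\spn\{v_1,\dots,v_r\}\). The functionals \(v_i+S_i^*g\) are then
independent modulo the same space. Hence the \(S_i^*g\) are independent
modulo \(H\).
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

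The coefficients in \eqref{eq:structure} are almost constant on weak
neighbourhoods of suitable distant points. This lets us replace the
family \(S_1,\dots,S_r\) by a single operator.

\begin{lemma}\label{lem:almost-linear}
Let \(h\) and \(U\) be as in Theorem~\ref{thm:structure}. There is a
constant \(M\) with the following property. For every \(\varepsilon>0\)
and every nonempty weakly open \(V\subset U\), there are a nonempty
weakly open \(V_1\subset V\) and an operator \(S:X\to Y\) such that
\(\|S\|\le M\) and
\[
  \|h(z)-Sz\|\le\varepsilon\|z\|+M\qquad(z\in V_1).
\]
\end{lemma}

\begin{proof}
For \(r=0\) take \(S=0\) and \(M=K\). Otherwise let \(V\) contain
\(z_0+H_\perp\), with \(H\subset X^*\) finite-dimensional. Applying the
last assertion of Theorem~\ref{thm:structure} \(r\) times, we find unit
vectors \(g_1,\dots,g_r\in Y^*\) such that the \(r^2\) functionals
\(S_i^*g_j\) are independent modulo \(H\). Given \(t>0\), we can
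therefore choose \(x\in z_0+H_\perp\) with \(g_j(S_ix)=t\delta_{ij}\).
Let \(V_1\) be the weakly open set of all \(z\in V\) such that
\[
  |g_j(S_iz)-t\delta_{ij}|<1,\qquad |g_j(h(z)-h(x))|<1
  \qquad(i,j\le r).
\]
It contains \(x\). For \(z\in V_1\), applying \(g_j\) to
\eqref{eq:structure} gives \(|t\lambda_j(z)-g_j(h(x))|\le1+2K\). Hence
\[
  |\lambda_j(z)-\lambda_j(x)|\le(2+4K)/t .
\]
For large \(t\), the operator \(S=\sum_i\lambda_i(x)S_i\) has the
required properties, with \(M=K\max\{1,\|S_1\|,\dots,\|S_r\|\}\).
\end{proof}

The next lemma excludes a difference of finitely many dimensions. We
use the Bartle--Graves theorem in Michael's form
\cite[Proposition~7.2]{Michael}: a quotient map of Banach spaces has a
continuous right inverse \(\sigma\) with \(\|\sigma(a)\|\le2\|a\|\).

\begin{lemma}\label{lem:index}
Let \(Y\ne\{0\}\) and \(d\ge1\). Let \(h\) be a weak homeomorphism from
a weakly open neighbourhood \(V\) of \(0\) in \(Y\oplus\mathbb R^d\)
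onto a weakly open subset of \(Y\), with \(h(0)=0\). Then there is no
constant \(C>0\) such that
\begin{equation}\label{eq:near-projection}
  \|h(y,s)-y\|\le\tfrac1{20}\|y\|+C\qquad((y,s)\in V).
\end{equation}
\end{lemma}

\begin{proof}
Suppose that \eqref{eq:near-projection} holds, and put \(\rho=10C\).
Choose in turn three convex weak neighbourhoods of zero, each defined
by finitely many functionals: a closed set \(W\subset V\) on which
\(s\) is bounded, a closed set \(W'\subset h(W)\), and an open set
\(W_0\subset W\) such that \(h(W_0)\) lies in the weak interior of
\(W'\). Next take a nonzero finite-dimensional \(H\subset Y^*\) so
large that
\begin{itemize}
\item \(H_\perp\subset h(W_0)\);
\item \(W'\) is invariant under translations by \(H_\perp\);
\item \(W\) and \(W_0\) are invariant under translations by
      \(H_\perp\times\{0\}\).
\end{itemize}

Let \(\pi:Y\to Q=Y/H_\perp\) be the quotient map, let \(n=\dim Q\), and
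let \(\sigma\) be a right inverse of \(\pi\) as above. Write
\(\bar\pi(y,s)=(\pi y,s)\), and define
\begin{gather*}
  B=\{a\in\pi(W'):\|a\|\le\rho\},\\
  A=\{(a,s)\in\bar\pi(W):\|a\|\le3\rho\},\qquad
  A_0=\{(a,s)\in\bar\pi(W_0):\|a\|<\rho/2\}.
\end{gather*}
The sets \(B\subset Q\) and \(A\subset Q\oplus\mathbb R^d\) are compact
convex neighbourhoods of zero, and \(A_0\subset A\) is an open convex
one. Thus \(\partial B\) is a sphere of dimension \(n-1\), while
\(A\setminus A_0\) deformation retracts radially onto the sphere
\(\partial A\) of dimension \(n+d-1\).

Consider the following subset of \(W\), with its weak topology:
\[
  Z=\{(y,s):\|y\|\le6\rho,\ \bar\pi(y,s)\in A\setminus A_0\}.
\]
The map \(\pi\circ h\) has no zero on \(Z\). Indeed, if
\(\pi h(y,s)=0\), then \(h(y,s)\in H_\perp\subset h(W_0)\), so
\((y,s)\in W_0\). Also \(\|\pi y\|\le6\rho/20+C<\rho/2\) by
\eqref{eq:near-projection}. This would put \(\bar\pi(y,s)\) in \(A_0\).

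For \(a\in\partial B\) we have \(\sigma(a)\in W'\), so we can define
\(\gamma(a)=h^{-1}(\sigma(a))\in W\). Write \(\gamma(a)=(y,s)\). From
\(\|\sigma(a)\|\le2\rho\) and \eqref{eq:near-projection} we get
\[
  \|y\|\le3\rho,\qquad \|\pi y-a\|\le\rho/4 .
\]
If \(\|a\|=\rho\), then \(\|\pi y\|>\rho/2\). Otherwise \(a\) lies on
the boundary of \(\pi(W')\). Then \(\sigma(a)\) is not in the weak
interior of \(W'\), and so \(\gamma(a)\notin W_0\). In both cases
\(\bar\pi\gamma(a)\in A\setminus A_0\). Thus \(\gamma\) maps
\(\partial B\) continuously into \(Z\).

The segment from \((y,s)\) to \((\sigma(\pi y),s)\) stays in \(Z\).
Hence \(\gamma\) is homotopic in \(Z\) to
\((\sigma\times\mathrm{id})\circ\bar\pi\circ\gamma\). Since \(d\ge1\),
the map \(\bar\pi\circ\gamma:\partial B\to A\setminus A_0\) is
null-homotopic, and \(\sigma\times\mathrm{id}\) maps
\(A\setminus A_0\) into \(Z\). It follows that \(\gamma\) is
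null-homotopic in \(Z\). But \(\pi\circ h\circ\gamma\) is the inclusion
of \(\partial B\) in \(Q\setminus\{0\}\), which is not null-homotopic.
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Only the implication from (iii) to (i) needs proof, and we may assume
that both spaces are nonzero. Let \(h\) be the given homeomorphism and
\(k\) its inverse. Apply Theorem~\ref{thm:structure} to \(h\) at a
point \(x_0\) and to \(k\) at \(h(x_0)\), obtaining neighbourhoods
\(U\) and \(U'\). Let \(M\ge1\) serve in Lemma~\ref{lem:almost-linear}
for both maps, and put \(\varepsilon=1/(80M)\).

Apply that lemma to \(h\) on \(U\cap k(U')\), and then to \(k\) on the
image of the resulting set. We obtain a nonempty weakly open
\(V\subset X\) and operators \(S:X\to Y\) and \(R:Y\to X\), of norm at
most \(M\), such that
\begin{equation}\label{eq:two-sided}
\begin{aligned}
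  \|h(z)-Sz\|&\le\varepsilon\|z\|+M &&(z\in V),\\
  \|k(y)-Ry\|&\le\varepsilon\|y\|+M &&(y\in h(V)).
\end{aligned}
\end{equation}
Substituting \(y=h(z)\) gives, for some constant \(C\),
\[
  \|z-RSz\|\le3M\varepsilon\|z\|+C\qquad(z\in V).
\]
The set \(V\) contains a translate of a closed subspace \(X_0\) of
finite codimension. Letting \(z\) tend to infinity along lines in this
translate, we see that \(\|(I-RS)|_{X_0}\|\le3M\varepsilon<1\). All the
operators \(I-t(I-RS)\), \(0\le t\le1\), are therefore bounded below on
\(X_0\), and so they are semi-Fredholm. The index of semi-Fredholm
operators is locally constant \cite[Theorem~IV.5.17]{Kato}. Hence
\(RS\) is Fredholm of index zero. By symmetry so is \(SR\). Thus \(S\)
and \(R\) are Fredholm, and \(\ind S=-\ind R\).

Suppose that these indices are nonzero. Interchanging \(X\) and \(Y\)
if necessary, we may assume that \(d=\ind S>0\). There is an operator
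\(J\) of finite rank such that \(P=S+J\) is surjective, with kernel of
dimension \(d\). Translate the domain and the range of \(h\) so that
\(0\in V\) and \(h(0)=0\). This changes only the additive constants in
\eqref{eq:two-sided}. Shrink \(V\) so that \(J\) is bounded on it. For
\(z\in V\) we then have
\[
  \|h(z)-Pz\|\le\varepsilon\|z\|+C_1,\qquad
  \|z\|=\|k(h(z))\|\le2M\|h(z)\|+C_1 .
\]
Since \(2M\varepsilon\le1/2\), these inequalities give
\(\|z\|\le4M\|Pz\|+C_2\), and consequently
\[
  \|h(z)-Pz\|\le\tfrac1{20}\|Pz\|+C_3\qquad(z\in V).
\]
Identify \(X\) linearly with \(Y\oplus\mathbb R^d\) in such a way that
\(P\) becomes the first projection. The last inequality now contradicts
Lemma~\ref{lem:index}.

Thus \(\ind S=0\), and a finite-rank perturbation of \(S\) is an
isomorphism of \(X\) onto \(Y\).
\end{proof}

\section{Consequences}\label{sec:consequences}

We begin with the generation classes. The first item below answers the
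question of Avil\'es and Kalenda \cite[Problem~10]{AK}.

\begin{corollary}\label{cor:classes}
Let \(1<p\le2\). Each of the following properties of a Banach space is
preserved by weak homeomorphisms.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item Being isomorphic to a subspace of a WCG space.
\item Being isomorphic to a subspace of a Hilbert generated space.
\item Being generated by some \(\ell_p(\Gamma)\), or by a
      superreflexive space.
\item Having an equivalent norm whose modulus of smoothness has power
      type \(p\).
\end{enumerate}
\end{corollary}

\begin{proof}
All these properties are isomorphic invariants, so
Theorem~\ref{thm:main} applies.
\end{proof}

Generation also passes through maps that are not injective. This gives
a nonlinear form of the theorem of Fang, Zhang, Xu and Liu.

\begin{corollary}\label{cor:open}
Let \(h:Z\to X\) be a map between Banach spaces that is continuous and
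open for the weak topologies. Then \(X\) is generated by
\(Z^r\oplus\mathbb R^m\) for some \(r,m\ge0\). In particular, if \(Z\)
has an equivalent norm whose modulus of smoothness has power type
\(p\), \(1<p\le2\), then \(X\) is generated by some \(\ell_p(\Gamma)\).
\end{corollary}

\begin{proof}
Take \(U\), \(S_1,\dots,S_r\) and \(K\) from
Theorem~\ref{thm:structure}, and let \(X_1\) be the closure of
\(S_1Z+\dots+S_rZ\). Every point of \(h(U)\) is within distance \(K\)
of \(X_1\). The weakly open set \(h(U)\) contains a translate of a
subspace \(X_0\) of finite codimension, and scaling shows that
\(X_0\subset X_1\). This proves the first assertion. Under the
smoothness assumption, \(Z\) is \(\ell_p\)-generated by
\cite[Theorem~1]{FZXL}, and hence so is \(Z^r\oplus\mathbb R^m\).
\end{proof}

Known results on linear classification now become statements about
topological spaces.

\begin{corollary}\label{cor:examples}
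\leavevmode
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item For infinite \(\Gamma\) and \(1\le p<q<\infty\), the spaces
      \(\ell_p(\Gamma)\) and \(\ell_q(\Gamma)\) are not weakly
      homeomorphic.
\item A Banach space weakly homeomorphic to a Hilbert space is
      isomorphic to it.
\item There is an infinite-dimensional Banach space \(X\) that is not
      weakly homeomorphic to \(X\times\mathbb R\), and there is one that
      is not weakly homeomorphic to \(X\times X\).
\end{enumerate}
\end{corollary}

\begin{proof}
The spaces in (i) are not isomorphic, by Pitt's theorem, and (ii) is a
special case of Theorem~\ref{thm:main}. For (iii), use Gowers' space,
which is not isomorphic to its hyperplanes \cite{Gowers}, and James'
space, which is not isomorphic to its square \cite{BP}.
\end{proof}

The weakly open sets in Theorem~\ref{thm:main} cannot be replaced by
unit balls. For \(1<p<2\), the classical Mazur map
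\((a_\gamma)\mapsto(|a_\gamma|^{p/2}\operatorname{sign}a_\gamma)\) is a
bijection from the unit ball of \(\ell_p(\Gamma)\) onto that of
\(\ell_2(\Gamma)\). It is a weak homeomorphism, because on both balls
the weak topology is that of coordinatewise convergence. For
uncountable \(\Gamma\), however, \(\ell_p(\Gamma)\) is not Hilbert
generated \cite[Proposition~7]{FZXL}. Thus the weak topology of the
unit ball does not determine the exponent of generation, whereas that
of any nonempty weakly open set does.

\end{document}
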